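\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Generic nonlinearities destroy Anderson localisation\\ for the wave equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the one-dimensional wave equation with a smooth, bounded and positive random potential, whose linear waves are all localised. We prove that for a Baire generic defocusing nonlinearity every finite energy solution spreads completely: its amplitude and its local energy tend to zero in time average.
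\end{abstract}

\section{Introduction}

Our goal is to decide whether Anderson localisation survives in the \emph{nonlinear wave equation with a random potential}
\begin{equation}\label{eq:main}
\partial_t^2u-\partial_x^2u+q(x)u+f(u)=0\ \text{ on }\R\times\R,\qquad (u,\partial_tu)|_{t=0}\in H^1\times L^2 .
\end{equation}
Here $u$ is real and $f\in C^1$ is \emph{defocusing}, that is $uf(u)\ge0$. The potential belongs to a class
\[
\cQ=\{q\in C^\infty(\R):\ q\ge A_0^{-1},\ \|q^{(j)}\|_{L^\infty}\le A_j\text{ for all }j\ge0\},
\]
where $(A_j)$ is an arbitrary sequence of positive numbers. Solutions are global and conserve the energy $\int e\,dx$, where
\[
e=\tfrac12(u_t^2+u_x^2+qu^2)+F(u),\qquad F(u)=\int_0^uf .
\]
The main example is the Anderson potential
\begin{equation}\label{eq:anderson}
q(x)=1+\sum_{n\in\Z}\xi_nV(x-n),
\end{equation}
where $0\le V\in C_c^\infty(-\frac12,\frac12)$ is not zero and the $\xi_n\in[0,1]$ are independent, identically distributed and not constant. All its realisations lie in one class $\cQ$. By \cite[Theorem 1.1]{DSS}, the operator $-\partial_x^2+q$ almost surely has pure point spectrum with exponentially decaying eigenfunctions. For $f=0$ every orbit is therefore precompact, and
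\begin{equation}\label{eq:linear}
\lim_{R\to\infty}\ \sup_{t}\int_{|x|>R}e(t,x)\,dx=0 .
\end{equation}

We prove that a generic nonlinearity produces the opposite behaviour for \emph{every} $q\in\cQ$ and \emph{every} initial datum:
\begin{equation}\label{eq:spread}
\frac1T\int_0^T\|u(t)\|_{L^\infty}dt\to0,\qquad \sup_{y\in\R}\frac1T\int_0^T\!\!\int_y^{y+1}e\,dx\,dt\to0\qquad(T\to\infty),
\end{equation}
uniformly for bounded data. Generic is meant in the sense of Baire. One may take either the space of defocusing $C^\infty$ functions with $f(u)=O(u^5)$, or the space of defocusing $C^2$ functions with $f(u)=o(u^2)$, which contains $u^3$. We also give explicit nonlinearities satisfying \eqref{eq:spread}; they may be chosen equal to $u^3$ outside an arbitrarily small neighbourhood of zero. The precise statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:local}.

\medskip

The question arises naturally from the global solution theory for waves in random media. For a white noise potential, Zachhuber \cite{Z} proved finite speed of propagation and used it to solve the cubic wave equation on $\R^2$ and $\R^3$, following the periodic theory of \cite{GUZ}; see also \cite{U,MZ}. Debussche and Weber \cite{DW} already describe well-posedness of such equations as a step towards problems like Anderson localisation. We address the dynamical question in one dimension and for smooth potentials. Our proof does not cover white noise, higher dimensions or the pure power $u^3$, and it gives no rate in \eqref{eq:spread}; see Remark~\ref{rem:limits}.

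Most earlier work on nonlinear localisation concerns lattices, and is surveyed in \cite{FKS}. Simulations show subdiffusive spreading \cite{PS,FKrS}, while the rigorous results point the other way. There are localised periodic, quasi-periodic and almost periodic solutions \cite{FSW,AF,BW}. Wave packets stay localised for very long times \cite{WZ,CSZ}, and in certain chains their maximum cannot decay like a power of time \cite{DGHH}. To our knowledge, complete spreading had not been proved for a model with a local nonlinearity whose linear part is Anderson localised.

When the linear operator has continuous spectrum, it is known that a nonlinearity can drain bound states by radiation. For small solutions this is the Fermi golden rule mechanism \cite{Sigal,SW,BC,CDKP}, and for nonlinearities concentrated at a point it yields global attractors \cite{KK}. For \eqref{eq:anderson} there is no continuous spectrum to radiate into. We use instead that the localisation length is unbounded at high frequency. The physical relevance of this feature of the continuum is pointed out in \cite{Flach,GMMP}.

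\medskip

The mechanism is as follows. In a smooth medium a wave of frequency $\lambda$ travels further than any power of $\lambda$ before it is reflected. Suppose now that $f$ has a weak singularity at a level $c>0$. A solution which oscillates through this level has level curves that are somewhere tangent to a light ray. At such points it emits waves of frequency $\lambda$ at a rate that is only polynomially small. If this went on for a positive proportion of the time, the solution would emit more than its total energy before any of it came back.

Two things have to be shown. First, different emissions must not cancel. We ensure this by choosing a singularity with a sign, namely by letting an even-order derivative of $f$ contain a positive Cantor measure. Second, the emitted waves must not be absorbed by the rest of the solution, about which we know only that its energy is finite. For this we show that the low-frequency energy has a speed of propagation strictly smaller than that of the emitted waves. The argument uses local energies with moving cutoffs, as in Tartar's method \cite{Tartar,Z}, and an interaction functional of the kind familiar from \cite{Bony,PV,IT}.

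\medskip

We use the following notation. Points of $\R^2$ are written $z=(t,x)$, and $\jb{t}=(1+t^2)^{1/2}$. We put $\cL=\partial_t^2-\partial_x^2+q$. A \emph{strip} of width $|I|$ is a set $\Sigma=\{t-x\in I\}$, where $I$ is an interval. For a square $Q$ or a strip $\Sigma$, the concentric dilates are $2Q$, $3\Sigma$, and so on. All convolutions and Fourier multipliers act in the \emph{time} variable. We fix an even smooth $0\le\chi\le1$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. The letters $M,N,\lambda$ denote powers of two, and
\[
P_{\le M}=\chi(D_t/M),\quad P_{>M}=1-P_{\le M},\quad P_1=P_{\le1},\quad P_M=P_{\le M}-P_{\le M/2},\quad \tilde P_M=P_{\le4M}-P_{\le M/8}.
\]
The symbol $\lesssim$ hides a constant that does not depend on the solution, on $q\in\cQ$, or on the frequency and time scales.

\medskip

Section~\ref{sec:flux} introduces the singular nonlinearity and the high-frequency waves, and bounds the interaction of these waves with a solution. In Section~\ref{sec:smooth} we deduce that solutions are regular on time average. Section~\ref{sec:rad} shows that, if the level $c$ is exceeded too often, there is a limiting solution which exceeds it without radiating. Section~\ref{sec:tangency} rules out such a solution. Section~\ref{sec:final} contains the main theorem, and the appendix lists the classical results that we use.

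\section{Energy fluxes and high-frequency waves}\label{sec:flux}

\subsection{The singular nonlinearity and the basic bounds}

Let $\cC\subset[1,2]$ be the Cantor set obtained by keeping, at each step, the first and the last eighth of every interval. Let $\mu$ be its natural probability measure. Then $\mu(I)\lesssim|I|^{1/3}$ for all intervals $I$, and for $\rho\le1$ the $\rho$-neighbourhood of $\cC$ has Lebesgue measure $\lesssim\rho^{2/3}$. We define
\begin{equation}\label{eq:g}
g_{k,c}(u)=\frac1{k!}\int(u-c\gamma)_+^k\,d\mu(\gamma).
\end{equation}
This function is nonnegative, vanishes for $u\le c$, and is a polynomial for $u\ge2c$. It is of class $C^{k,1/3}$, and its derivative of order $k+1$ is a positive measure with support $c\,\cC$.

Throughout Sections~\ref{sec:flux}--\ref{sec:tangency} we fix $\cQ$, numbers $E,c,\varepsilon>0$, an \emph{odd} integer $k\ge7$, and a defocusing nonlinearity
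\begin{equation}\label{eq:f}
f=f_0+\varepsilon g,\qquad g=g_{k,c},\qquad f_0\in C^{k+2}(\R),\qquad f_0^{(j)}(0)=0\ \text{ for }j\le4 .
\end{equation}
Implicit constants may depend on these data. We put $\sigma=k+\frac13$. Let $\cS$ be the set of all solutions of \eqref{eq:main}, with any $q\in\cQ$, that have energy at most $E$. It is invariant under translations and under $x\mapsto-x$. With $p=-u_tu_x$ we have
\[
\partial_te+\partial_xp=0,\qquad e\mp p=\tfrac12(u_t\pm u_x)^2+\tfrac12qu^2+F(u).
\]
A \emph{marked family} for $u$ is a set of points $z_n=(t_n,x_n)$, indexed by $n\in\cN\subset\Z$, with $t_n\in[n,n+1]$ and $u(z_n)\ge c$.

\begin{lemma}\label{lem:basic}
The following hold for $u\in\cS$.
\begin{enumerate}[i.]
\item We have $|u|\lesssim1$ and $|u(z)-u(z')|\lesssim|z-z'|^{1/2}$. Every sequence in $\cS$ has a subsequence converging locally uniformly to an element of $\cS$.
\item If $\Sigma$ is a strip of width $D$, then $\iint_\Sigma(e-p)\le ED$. Consequently, if $D\ge1$, then $\Sigma$ contains $O(D)$ points of any marked family. Moreover $|\{x:u(\tau+x,x)\ge c\}|\lesssim1$, and $u(\tau+x,x)\to0$ as $|x|\to\infty$, locally uniformly in $\tau$.
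\item For almost every $x$ and all $t_0$ we have $\int_{t_0}^{t_0+1}u_t^2(t,x)\,dt\lesssim1$.
\item A marked family whose times lie in an interval of length $T\ge1$ is covered by $O(1)$ squares of side $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds in (i) follow from $\|h\|_{L^\infty}^2\lesssim\|h\|_{L^2}\|h'\|_{L^2}$ and the energy bound. Compactness follows from the Arzel\`a--Ascoli theorem, applied to $u$ and $q$, from lower semicontinuity of the energy, and from uniqueness of weak solutions with bounded energy.

For (ii) consider
\begin{equation}\label{eq:stream}
\Theta(t,x)=\int_{-\infty}^xe(t,y)\,dy,\qquad 0\le\Theta\le E,\qquad d\Theta=e\,dx-p\,dt,
\end{equation}
and integrate $(\partial_t+\partial_x)\Theta=e-p$ over $\Sigma$. The consequences hold because $u^2\lesssim e-p$ and $u$ is uniformly continuous.

For (iii), the functions $(\partial_t\mp\partial_x)(u_t\pm u_x)=-qu-f(u)$ are bounded, so we can compare $u_t\pm u_x$ with their values at time $t_0$ along light rays.

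For (iv), the energy in $[x_n-1,x_n+1]$ at time $t_n$ is $\gtrsim1$. Since $|p|\le e$, so is the energy in $[x_n-T-1,x_n+T+1]$ at the beginning of the time interval. Only $O(1)$ of these intervals can be disjoint.
\end{proof}

We measure the local amplitude of $u$, and of its high frequencies, by
\[
m(t,x)=\sup_{t'}\frac{|u(t',x)|}{\jb{t-t'}},\qquad m_N(t,x)=\sup_{t'}\frac{|P_{>N}u(t',x)|}{\jb{t-t'}} .
\]
Note that $m(t,x)\lesssim\jb{t-t'}m(t',x)$. If $m(t,x)=0$, then $u(\cdot,x)\equiv0$, and we read $m^{-2}\cdot0$ as $0$. For $T\ge1$ put
\[
\|h\|_T=\sup_{|I|=T}\|h\|_{L^2(I\times\R)},
\]
the supremum being over time intervals. We also fix an even function $K(t)\approx\jb{t}^{-2}$ with Fourier support in $[-1,1]$. One obtains it by convolving $\jb{t}^{-2}$ with a nonnegative even Schwartz function having that Fourier support.

We call $\varrho$ a \emph{standard kernel} if $|\varrho(t)|\lesssim M\jb{Mt}^{-10}$ for some $M\ge1$. By the inequalities of Minkowski and Cauchy--Schwarz,
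\begin{equation}\label{eq:kernel}
|\varrho*u|\lesssim m,\qquad \|m^{\pm2}\,\varrho*h\|_T\lesssim\|m^{\pm2}h\|_T,\qquad K*|\varrho*h|^2\lesssim K*|h|^2 .
\end{equation}
In particular, Bernstein's inequalities in $t$ hold with these weights.

\subsection{Waves of high frequency}

We use the WKB construction, regarding $x$ as the evolution variable. Put
\[
\kappa(x,\omega)=\omega+\sum_{j=1}^{10k}\kappa_j(x)\omega^{1-2j},\qquad
\Phi_\pm(x,\omega)=\Big(\frac\omega\kappa\Big)^{1/2}\exp\Big(\mp i\int_0^x\kappa(y,\omega)\,dy\Big).
\]
For large $|\omega|$, both functions solve
\begin{equation}\label{eq:wkb}
\partial_x^2\Phi+(\omega^2-q)\Phi=r\Phi,\qquad r=\omega^2-q-\kappa^2+|\kappa|^{1/2}\partial_x^2|\kappa|^{-1/2}.
\end{equation}
The coefficient of $\omega^{2-2j}$ in $r$ is $-2\kappa_j$ plus a polynomial in $q,\kappa_1,\dots,\kappa_{j-1}$ and their derivatives. We choose the $\kappa_j$ so that these coefficients vanish. Then the $\kappa_j$ are real and bounded with all their derivatives, $\kappa_1=-q/2$, and $r=O(|\omega|^{-20k})$.

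Let $M$ be large. A \emph{right-moving wave of frequency $M$} is a function $\psi(\cdot,x)=\Phi_+(x,D_t)a$, where $a\in L^2(\R)$ is real with spectrum in $\{M/4\le|\omega|\le4M\}$. Left-moving waves are defined with $\Phi_-$. Such waves are real, and we set $\|\psi\|=\|a\|_{L^2}$. For every $x$ we have $\|\psi(\cdot,x)\|_{L^2}\approx\|\psi\|$, and the scalar product associated with $\|\cdot\|$ is
\begin{equation}\label{eq:scalar}
(\psi,\psi')=\int\psi(t,x)\,\big[\tfrac\kappa\omega(x,D_t)\psi'\big](t,x)\,dt .
\end{equation}
None of this depends on the choice of the origin in $x$.

\begin{lemma}\label{lem:waves}
There is $C_1=C_1(\cQ)$ such that right-moving waves of frequency $M$ have the following properties.
\begin{enumerate}[i.]
\item For every $x$ we have $\|\cL\psi(\cdot,x)\|_{L^2}\lesssim M^{-20k}\|\psi\|$, and $\psi_t+\psi_x=M^{-1}\varrho*\psi$ with a standard kernel $\varrho$ depending on $x$.
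\item We have $\|\psi\|_{L^4_xL^\infty_t}\lesssim M^{3/4}\|\psi\|$.
\item Let $\psi(\cdot,0)=P_M\phi$, where $\|\phi\|_{L^2}=1$ and $\operatorname{supp}\phi\subset[-R,R]$. Then
\[
\|\psi(\cdot,x)-(P_M\phi)(\cdot-x)\|_{L^2}\lesssim\jb{x}M^{-1},
\]
and $|\psi(t,x)|\lesssim_{n,R}M^{-n}\jb{t-x}^{-2}$ for all $n$ whenever $|t-x|\ge R+1+C_1M^{-2}|x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cL\psi=-r(x,D_t)\psi$. The function $\psi_t+\psi_x$ is obtained from $\psi$ by the multiplier $i(\omega-\kappa)-\kappa_x/(2\kappa)$, which is a symbol of order $-1$. This gives (i).

Since $q\ge A_0^{-1}$, we have $|\partial_\omega^2\int_y^x\kappa|\approx M^{-3}|x-y|$ for $|\omega|\approx M$. By van der Corput's lemma, the multiplier $\Phi_+(x,\omega)\overline{\Phi_+(y,\omega)}$, smoothly restricted to $|\omega|\approx M$, has a kernel bounded by $CM^{3/2}|x-y|^{-1/2}$. Now (ii) follows from the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.

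Finally, $\psi(\cdot+x,x)$ is obtained from $\psi(\cdot,0)$ by the multiplier
\[
\big(\kappa(0,\omega)/\kappa(x,\omega)\big)^{1/2}e^{-i\vartheta},\qquad \vartheta=\int_0^x(\kappa-\omega),\qquad|\partial_\omega^j\vartheta|\lesssim|x|M^{-1-j}.
\]
This gives the first bound in (iii). Suppose that $|\tau|\ge1+C_1M^{-2}|x|$ with $C_1$ large. Then the phase $\omega\tau-\vartheta$ has derivative at least $|\tau|/2$ in modulus. Integration by parts bounds the frequency-localised kernel at $\tau$ by $C_nM(M|\tau|)^{-n}$, which gives the second bound.
\end{proof}

\subsection{The energy of the low frequencies}

For $u\in\cS$ and $N\ge32$ let $v=P_{\le N}u$ and
\begin{gather*}
e_N=K*\big(\tfrac12(v_t^2+v_x^2+qv^2)+F(u)\big),\qquad p_N=-K*(v_tv_x),\qquad \ell_N=e_N-p_N,\\
S_N=K*\big(u_tf(u)-v_tP_{\le N}f(u)\big).
\end{gather*}
Since $\cL v=-P_{\le N}f(u)$, we have the balance law
\begin{equation}\label{eq:balance}
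\partial_te_N+\partial_xp_N=S_N .
\end{equation}
Moreover $\ell_N\approx K*\big((v_t+v_x)^2+v^2+F(u)\big)$, and \eqref{eq:kernel} gives $K*v_t^2\lesssim N^2K*v^2$. Hence, for some constant $C_2$,
\begin{equation}\label{eq:slow}
K*v^2\lesssim\ell_N\lesssim K*(e-p),\qquad |p_N|\le e_N\le C_2N^2\ell_N,\qquad\int e_N\,dx\lesssim1 .
\end{equation}
The middle inequality says that the low-frequency energy moves with velocity at most $1-(C_2N^2)^{-1}$. A wave of much higher frequency overtakes it, and so meets it only once. The next lemma makes this precise.

\begin{lemma}\label{lem:trans}
There is a power of two $C_0$ with the following property. Let $M$ be large and $32\le N\le M/C_0$. Let $Q$ be a square of side $T\in[1,M^{4k}]$, and let $\Sigma$ be $\R^2$ or a strip of width $D\ge1$. Then for $u\in\cS$ and every right-moving wave $\psi$ of frequency $M$,
\[
\iint_{Q\cap\Sigma}m^4\psi^2\lesssim\Big(1+\|S_N\|_{L^1(3Q\cap3\Sigma)}+\|1_{Q\cap\Sigma}\,m_N\|_{L^4_xL^\infty_t}^4\Big)\|\psi\|^2 .
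\]
\end{lemma}

\begin{proof}
Let $\|\psi\|=1$. On a time interval $I$ of unit length, Lemma~\ref{lem:basic}(iii) gives
\[
\sup_Iv^4\lesssim\int_Iv^2\,dt\int_I(v^2+v_t^2)\,dt\lesssim\int_Iv^2\,dt .
\]
Therefore $m^4\lesssim m_N^4+K*v^2\lesssim m_N^4+\ell_N$. The contribution of $m_N^4$ is bounded by the last term in the statement. Also, $\ell_N$ changes by a bounded factor under time shifts of size at most one. It thus remains to bound $\iint\zeta\,\ell_N\,K*\psi^2$. Here $\zeta=\zeta_Q(t,x)\zeta_\Sigma(t-x)$, and the two factors are cutoffs that equal $1$ on $2Q$ and $2\Sigma$, are supported in $3Q$ and $3\Sigma$, and have derivatives $O(1/T)$ and $O(1/D)$.

Put $\tilde e=\frac12K*(\psi_t^2+\psi_x^2+q\psi^2)$ and $\tilde p=-K*(\psi_t\psi_x)$. By Lemma~\ref{lem:waves}(i) and \eqref{eq:kernel},
\[
0\le\tilde e-\tilde p\lesssim K*\psi^2,\qquad \tilde p\approx M^2K*\psi^2 .
\]
Together with \eqref{eq:slow} this yields, if $C_0$ is large,
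\begin{equation}\label{eq:det}
e_N\tilde p-p_N\tilde e=\ell_N\tilde p-p_N(\tilde e-\tilde p)\gtrsim M^2\ell_N\,K*\psi^2 .
\end{equation}
The function $\tilde\Theta(t,x)=\int_{-\infty}^t\tilde p\,dt'$ satisfies
\[
0\le\tilde\Theta\lesssim M^2,\qquad\tilde\Theta_t=\tilde p,\qquad\tilde\Theta_x=-\tilde e+O(M^{1-20k}).
\]
Testing \eqref{eq:balance} with $\zeta\tilde\Theta$, we find
\[
\iint\zeta\,(e_N\tilde p-p_N\tilde e)=-\iint\zeta\tilde\Theta S_N-\iint\tilde\Theta\,(e_N\zeta_t+p_N\zeta_x)+O(TM^{1-20k}).
\]
By \eqref{eq:slow} and Lemma~\ref{lem:basic}(ii),
\[
\iint|e_N\zeta_t+p_N\zeta_x|\lesssim\frac1T\iint_{3Q}e_N+\frac1D\iint_{3\Sigma}\ell_N\lesssim1,
\]
where the term with $D$ is absent if $\Sigma=\R^2$. We conclude by \eqref{eq:det}.
\end{proof}

\section{Smoothing on polynomially long time intervals}\label{sec:smooth}

A solution in $\cS$ is in general no better than $H^1$ at any given time. We now show that, where its amplitude is not small, it is much more regular on time average. Taking suprema over $u\in\cS$ and over time intervals $I$ of length $T$, define
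\begin{gather*}
a_M(T)=\sup M\|m^2P_Mu\|_T,\qquad b_M(T)=\sup M^{1/4}\|P_Mu\|_{L^4_xL^\infty_t(I)},\\
h_M(T)=\sup\|m^{-2}P_Mf(u)\|_T .
\end{gather*}
These quantities increase with $T$, and they grow at most by a factor $n^{1/2}$ when $T$ is multiplied by an integer $n$. Furthermore
\begin{equation}\label{eq:base}
a_M(1)+b_M(1)\lesssim1 .
\end{equation}
For $a_M$ this is the energy bound. For $b_M$ we use
\[
\sup_{|t-t_0|\le1}|P_Mu(t,x)|\lesssim M^{-1/2}\big\|\jb{t-t_0}^{-1}(|u|+|u_t|)(t,x)\big\|_{L^2_t}.
\]
The last norm is bounded in $L^2_x$ by the energy, and in $L^\infty_x$ by Lemma~\ref{lem:basic}.

\begin{lemma}\label{lem:moser}
For $M\ge2$, $T\ge1$ and $u\in\cS$,
\begin{align}
h_M(T)&\lesssim\sum_{N>M}N^{-1}a_N(T)+M^{-\sigma}\sum_{N\le M}N^ka_N(T),\label{eq:moser1}\\
\|m^{-2}P_Mf_0(u)\|_T&\lesssim\sum_{N>M}N^{-1}a_N(T)+M^{-k-2}\sum_{N\le M}N^{k+1}a_N(T).\label{eq:moser2}
\end{align}
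\end{lemma}

\begin{proof}
Let $v=P_{\le M}u$, so that $|v|\lesssim m$. We have $|f(u)-f(v)|\lesssim m^4|u-v|$, and likewise for $f_0$. This accounts for the sums over $N>M$.

Let $j\ge5$ and let $\varphi\in C^j$ vanish at $0$ together with its first four derivatives. Then $|\varphi^{(i)}(v)|m^{i-1}\lesssim\|\varphi\|_{C^j}m^4$ for $1\le i\le j$, the norm being taken on a fixed bounded interval. For fixed $x$, the weight $m$ is comparable to a constant on each unit time interval. Applying the chain rule and Lemma~\ref{lem:GN} on these intervals, we get
\begin{equation}\label{eq:chain}
\|m^{-2}P_M\varphi(v)\|_T\lesssim M^{-j}\|m^{-2}\partial_t^j\varphi(v)\|_T\lesssim M^{-j}\|\varphi\|_{C^j}\sum_{N\le M}N^{j-1}a_N(T).
\end{equation}
The choice $\varphi=f_0$, $j=k+2$ gives \eqref{eq:moser2}.

Let $g^\flat$ be the mollification of $g$ by a kernel supported in $[-c/2M,c/2M]$ whose moments of order $1,\dots,k$ vanish. Then
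\[
\|g^\flat\|_{C^{k+1}}\lesssim M^{2/3},\qquad|(g-g^\flat)(v)|\lesssim M^{-\sigma}1_{v>c/2}\lesssim M^{-\sigma}m^4|v| .
\]
Now \eqref{eq:moser1} follows from \eqref{eq:chain} with $\varphi=f_0+\varepsilon g^\flat$ and $j=k+1$.
\end{proof}

\begin{proposition}\label{prop:smooth}
For every $0\le s<\sigma$ we have
\begin{equation}\label{eq:smooth}
a_M(T)+b_M(T)\lesssim_s1+T^{1/2}M^{-s}\qquad\text{for all }M,T\ge1 .
\end{equation}
Moreover, for $u\in\cS$, $N\ge32$ and time intervals $I$ of length at most $N^{2s}$,
\begin{equation}\label{eq:source}
\|S_N\|_{L^1(I\times\R)}+\|m_N\|_{L^4_xL^\infty_t(I)}\lesssim_s1 .
\end{equation}
\end{proposition}

\begin{proof}
By subdividing time intervals, it suffices to prove \eqref{eq:smooth} for $T=M^{2s}$. For $s=0$ this is \eqref{eq:base}. Assume \eqref{eq:smooth} for some $s<\sigma$, and put
\[
\delta=\tfrac1{10}\min(\tfrac13,\sigma-s),\qquad s'=s+\delta .
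\]
We prove both \eqref{eq:smooth} and \eqref{eq:source} for $s'$. This is enough, since the iterates of $s\mapsto s'$ converge to $\sigma$.

\emph{Step 1: the source terms.} For $T\lesssim M^{2s'}$, the hypothesis and \eqref{eq:moser1} give
\begin{equation}\label{eq:gain}
a_M(T)+b_M(T)\lesssim M^\delta,\qquad h_M(T)\lesssim M^\delta\big(M^{-1/3}+M^{s-\sigma}\big)\log M\lesssim M^{-8\delta}.
\end{equation}
In the definition of $S_N$, decompose $u_t$ and $f(u)$ into pieces $P_Mu_t$ and $P_{M'}f(u)$. Convolution with $K$ removes all frequencies outside $[-1,1]$. Hence only terms with $M\ge N/2$ and $M/4\le M'\le4M$ remain. For $T=|I|=N^{2s'}$ we obtain
\[
\|S_N\|_{L^1(I\times\R)}\lesssim\sum_{M\ge N/2}\ \sum_{M/4\le M'\le4M}a_M(T)h_{M'}(T)\lesssim1,\qquad
\|m_N\|_{L^4_xL^\infty_t(I)}\lesssim\sum_{M>N}M^{-1/4}b_M(T)\lesssim1 .
\]
This is \eqref{eq:source} for $s'$.

\emph{Step 2: linear estimates.} Let $T=M^{2s'}$. We may assume that $M$ is large, since bounded $M$ are covered by \eqref{eq:base}. Put $U_\pm(x)=\Phi_\pm(x,D_t)1_{M/4\le|D_t|\le4M}$. We apply Lemma~\ref{lem:trans} with $N=M/C_0$ and $\Sigma=\R^2$, to $u$ and to its reflection. With Step~1 this gives $\|m^2U_\pm a\|_{L^2(Q)}\lesssim\|a\|_{L^2}$ on squares of side at most $3T$. The same bound holds trivially in $L^\infty_xL^2_t$, and hence in $L^{\nu'}_xL^2_t$ for $2\le\nu'\le\infty$.

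Choose $\nu\in(1,2)$ with $\frac1\nu-\frac12=\frac\delta{3k}$, so that $T^{1/\nu-1/2}\le M^\delta$. Write
\[
\|w\|_{X(Q)}=M\|m^2w\|_{L^2(Q)}+M^{1/4}\|w\|_{L^4_xL^\infty_t(Q)},\qquad
\mathcal D_\pm G(x)=\int_{y<x}U_\pm(x)D_t^{-1}U_\pm(y)^*G(y)\,dy .
\]
Let $G$ be supported in a square of side $3T$. Duality, Lemma~\ref{lem:waves}(ii) and Lemma~\ref{lem:CK} give
\begin{equation}\label{eq:duh1}
\|\mathcal D_\pm G\|_{X(Q)}\lesssim\|m^{-2}G\|_{L^\nu_xL^2_t}\lesssim M^\delta\|m^{-2}G\|_{L^2}.
\end{equation}
For general $G$, Minkowski's inequality gives
\begin{equation}\label{eq:duh2}
\|\mathcal D_\pm G\|_{X(Q)}\lesssim\|G\|_{L^1_xL^2_t}.
\end{equation}

\emph{Step 3: Duhamel's formula in $x$.} Tile a slab $I\times\R$, $|I|=T$, by squares $Q$ of side $T$. For the square with centre $(t_Q,x_Q)$ let
\[
\zeta=\zeta_1\Big(\frac{t-t_Q}T\Big)\zeta_2\Big(\frac{x-x_Q}T\Big),\qquad w=\zeta P_Mu .
\]
Here $\zeta_1,\zeta_2$ are Schwartz functions which are at least $1$ on $[-\frac12,\frac12]$, and $\hat\zeta_1$ and $\zeta_2$ are supported in $[-1,1]$. The function $w$ has compact support in $x$ and time spectrum in $\{M/4\le|\omega|\le4M\}$. It solves
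\[
(\cL+r(x,D_t))w=G,\qquad G=-\zeta P_Mf(u)+B_Q,\qquad B_Q=[\cL,\zeta]P_Mu+r(x,D_t)w .
\]
The Wronskian of $\Phi_+$ and $\Phi_-$ is $2i\omega$. By \eqref{eq:wkb} and variation of constants, $w=\frac1{2i}(\mathcal D_+G-\mathcal D_-G)$. Since the derivatives of $\zeta$ are $O(1/T)$, the energy bound gives
\[
\sum_Q\|B_Q\|_{L^1_xL^2_t}^2\lesssim T\sum_Q\|B_Q\|_{L^2}^2\lesssim1 .
\]
By \eqref{eq:duh1} and \eqref{eq:duh2},
\[
\|P_Mu\|_{X(Q)}\lesssim M^\delta\sum_{j\in\Z}\jb{j}^{-2}\|m^{-2}P_Mf(u)\|_{L^2(3Q+(jT,0))}+\|B_Q\|_{L^1_xL^2_t}.
\]
We sum in $\ell^2$ over $Q$ and use \eqref{eq:gain}. The result is $a_M(T)+b_M(T)\lesssim M^\delta h_M(3T)+1\lesssim1$.
\end{proof}

\section{A solution that does not radiate}\label{sec:rad}

In this section $R\ge1$ is fixed, and constants may depend on it. Put $C_3=2R+2+C_1$, and choose a power of two $C_4\ge C_0$ with $C_4^2\ge4C_2C_3$. With a large frequency $\lambda$ we associate the scales
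\begin{equation}\label{eq:scales}
T=\lambda^{2k+2.58},\qquad D=\lambda^{-2}T,\qquad N=\lambda/C_4,\qquad L=\log\lambda .
\end{equation}
We use Proposition~\ref{prop:smooth} with $s=k+0.31$, so that $D=\lambda^{2s-0.04}$.

\begin{definition}
For $u\in\cS$ and $z\in\R^2$ write $u^z=u(z+\cdot)$. We call $z$ \emph{$\lambda$-clear} if $u^z<c$ on the compact set
\[
\mathcal W_\lambda=\{L\le|x|\le2T,\ \ |t-x|\le2R+2+C_1\lambda^{-2}|x|\}.
\]
We call $z$ \emph{$\lambda$-radiating} if it is $\lambda$-clear and
\[
\|P_\lambda G^z_\lambda\|_{L^2(-R,R)}>\lambda^{-k-1.27},\qquad\text{where}\quad G^z_\lambda(\tau)=\int_{|x|\le L}g(u^z(\tau+x,x))\,dx .
\]
\end{definition}

A radiating point emits a wave of frequency $\lambda$ whose path is free of other singular sources. Such points are rare, because the total energy is finite.

\begin{proposition}\label{prop:rare}
Let $u\in\cS$ and let $\lambda$ be large. A marked family of $\lambda$-radiating points whose times lie in an interval of length $T$ has $O(\lambda^{-0.01}T)$ elements.
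\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(iv) we may assume that the points $z_n$, $n\in\cN$, lie in one square $Q$ of side $T$. Clearly $\#\cN\lesssim T$. We call a quantity \emph{negligible} if it is $O(\lambda^{-j})$ for every $j$.

\emph{Step 1: the test wave.} For each $n$ choose a real $\phi_n$, supported in $[-R,R]$ and of unit $L^2$ norm, with
\[
\int G^{z_n}_\lambda\,P_\lambda\phi_n\,d\tau>\lambda^{-k-1.27}.
\]
Let $\psi_n$ be the right-moving wave with $\psi_n(t_n+\cdot,x_n)=P_\lambda\phi_n$. We evaluate \eqref{eq:scalar} at $x=x_{n'}$ and use Lemma~\ref{lem:waves}(iii). This shows that $(\psi_n,\psi_{n'})$ is negligible unless $(t,x)=z_{n'}-z_n$ satisfies $|t-x|\le2R+2+C_1\lambda^{-2}|x|$. In that case $|x|<L$, because $z_n$ is $\lambda$-clear and $u(z_{n'})\ge c$. This leaves $O(L)$ values of $n'$ for each $n$. Hence
\begin{equation}\label{eq:orth}
\Big\|\sum_{n\in\cN'}\psi_n\Big\|^2\lesssim L\,\#\cN'\qquad\text{for all }\cN'\subset\cN .
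\end{equation}
Let $\psi=\sum_{n\in\cN}\psi_n$, and let $\zeta$ be a smooth cutoff at scale $T$ which equals $1$ on $2Q$ and is supported in $3Q$. The energy bound gives $\|[\cL,\zeta]u\|_{L^1_xL^2_t}\lesssim1$. By the equation and Lemma~\ref{lem:waves}(i),
\begin{equation}\label{eq:total}
\Big|\iint\zeta f(u)\psi\Big|=\Big|\iint\big(\psi\,[\cL,\zeta]u-\zeta u\,\cL\psi\big)\Big|\lesssim\|\psi\|\lesssim(LT)^{1/2}=L^{1/2}\lambda^{-k-1.29}T .
\end{equation}
We now treat the two parts of $f$ separately. Lemma~\ref{lem:moser} and \eqref{eq:smooth} give
\begin{equation}\label{eq:two}
\|\tilde P_\lambda g(u)\|_T\lesssim\lambda^{-s}T^{1/2},\qquad\|m^{-2}\tilde P_\lambda f_0(u)\|_T\lesssim\lambda^{-s-1}T^{1/2}.
\end{equation}

\emph{Step 2: the singular part.} The function $g(u)$ vanishes on $z_n+\mathcal W_\lambda$. So, up to a negligible error, $\iint\zeta g(u)\psi_n$ equals the integral of $g(u)\psi_n$ over $\{|x-x_n|\le L\}$. There we replace $\psi_n$ by $(P_\lambda\phi_n)(t-t_n-x+x_n)$, which produces $\int G_\lambda^{z_n}P_\lambda\phi_n$.

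The difference of the two functions has time spectrum in $\{\lambda/2\le|\omega|\le2\lambda\}$. By Lemma~\ref{lem:waves}(iii) it has $L^2_t$ norm $O(L/\lambda)$, and it is negligible outside a square $Q_n$ of side $O(L)$ around $z_n$. The replacement therefore costs at most $CL^{3/2}\lambda^{-1}\|\tilde P_\lambda g(u)\|_{L^2(Q_n)}$, plus a negligible term. Each point lies in $O(L)$ of the squares $Q_n$. Summing over $n$ and using \eqref{eq:two}, we obtain
\begin{equation}\label{eq:sing}
\iint\zeta g(u)\psi\ge\lambda^{-k-1.27}\#\cN-CL^2\lambda^{-s-1}T .
\end{equation}

\emph{Step 3: the regular part.} Partition the plane into strips $\Sigma_i$ of width $D$, and let $\psi^i$ be the sum of the $\psi_n$ with $z_n\in\Sigma_i$. By \eqref{eq:orth} and Lemma~\ref{lem:basic}(ii),
\[
\|\psi^i\|^2\lesssim LD,\qquad\sum_i\|\psi^i\|^2\lesssim LT .
\]
On $3Q$, the wave $\psi^i$ is negligible outside $\Omega_i=3Q\cap C\Sigma_i$, for a suitable constant $C$. The strips $3C\Sigma_i$ have bounded overlap. Lemma~\ref{lem:trans} thus yields
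\[
\sum_i\|m^2\psi^i\|_{L^2(\Omega_i)}^2\lesssim LT+LD\Big(\|S_N\|_{L^1(9Q)}+\sum_i\|1_{\Omega_i}m_N\|_{L^4_xL^\infty_t}^4\Big).
\]
Cut $9Q$ into $O(\lambda^{-2s}T)$ time slabs of length $N^{2s}$. For fixed $x$, each slab meets $O(\lambda^{2s}/D)$ of the sets $\Omega_i$. By \eqref{eq:source}, the bracket is $O(\lambda^{-2s}T+T/D)=O(T/D)$. So the whole right-hand side is $O(LT)$.

The function $(1-\tilde P_\lambda)(\zeta\psi)$ is negligible in $L^1$. Up to negligible terms, the Cauchy--Schwarz inequality and \eqref{eq:two} now give
\begin{equation}\label{eq:reg}
\Big|\iint\zeta f_0(u)\psi\Big|\lesssim\sum_i\|m^2\psi^i\|_{L^2(\Omega_i)}\|m^{-2}\tilde P_\lambda f_0(u)\|_{L^2(\Omega_i)}\lesssim L^{1/2}\lambda^{-s-1}T .
\end{equation}
Since $s+1=k+1.31$, the bounds \eqref{eq:total}, \eqref{eq:sing} and \eqref{eq:reg} imply $\#\cN\lesssim L^2\lambda^{-0.02}T$.
\end{proof}

To use this we need a criterion for a point to be clear. It comes from finite speed of propagation for \eqref{eq:balance}, with $t-x$ playing the role of time. Put
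\[
\mathcal V_\lambda=\{|x|\le3T,\ |t-x|\le2C_3D\}.
\]

\begin{lemma}\label{lem:clear}
Let $u\in\cS$ satisfy $\|S_N\|_{L^1(\mathcal V_\lambda)}\to0$ as $\lambda\to\infty$. Then the origin is $\lambda$-clear for all large $\lambda$.
\end{lemma}

\begin{proof}
We use the coordinates $(\tau,x)=(t-x,x)$. On the part of $\mathcal W_\lambda$ where $|x|\le\lambda^2$, we have $|\tau|\le C_3$ and $|x|\ge L$. There $u<c$ for large $\lambda$, by Lemma~\ref{lem:basic}(ii).

Suppose that $u\ge c$ at a point $(\tau_0,x_0)$ of the remaining part, so that $\lambda^2\le|x_0|\le2T$ and $|\tau_0|\le C_3\lambda^{-2}|x_0|$. Since $|P_{>N}u|\lesssim N^{-1/2}$, we have $P_{\le N}u\ge c/2$ on a disc of fixed radius around this point. By \eqref{eq:slow},
\[
\int_{|x-x_0|\le1}\ell_N(\tau_0,x)\,dx\gtrsim1 .
\]
In the present coordinates \eqref{eq:balance} reads $\partial_\tau\ell_N+\partial_xp_N=S_N$, and $|p_N|\le C_2N^2\ell_N$. For $\tau$ between $0$ and $\tau_0$ let
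\[
\varphi(\tau,x)=\chi_0\big(|x-x_0|-C_2N^2|\tau-\tau_0|\big),
\]
where $\chi_0$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Then $|\varphi_\tau|=C_2N^2|\varphi_x|$, and $\varphi$ decreases as $\tau$ moves towards $\tau_0$. Differentiating $\int\varphi\,\ell_N\,dx$, we get
\[
\int\varphi\,\ell_N\big|_{\tau=\tau_0}dx\le\int\varphi\,\ell_N\big|_{\tau=0}dx+\iint\varphi\,|S_N| .
\]
By the choice of $C_4$, we have $|x-x_0|\le2+|x_0|/4\le|x_0|/2$ on the support of $\varphi$. Therefore
\[
1\lesssim\iint_{|x|\ge\lambda^2/2}K(t-x)\,(e-p)\,dt\,dx+\|S_N\|_{L^1(\mathcal V_\lambda)} .
\]
The function $K(t-x)(e-p)$ is integrable on $\R^2$ by Lemma~\ref{lem:basic}(ii). So the right-hand side tends to zero, and the inequality fails for large $\lambda$.
\end{proof}

For $\eta>0$ and a time $T_*\ge1$ define
\begin{equation}\label{eq:density}
\theta_\eta(T_*)=\sup_{u\in\cS}\frac1{T_*}\#\big\{n\in\Z\cap[0,T_*]:\ u(z)\ge c+\eta\text{ for some }z\in[n,n+1]\times\R\big\}.
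\end{equation}

\begin{proposition}\label{prop:limit}
Suppose that $\theta_\eta(T_*)$ does not tend to zero as $T_*\to\infty$. Then there is $u\in\cS$ with $u(0)\ge c+\eta$ and the following two properties.
\begin{enumerate}[i.]
\item Locally in the open set $\Omega=\{u>c/2\}$ we have $u\in L^2_xH^{k+1.3}_t$.
\item The functions $G_\pm(\tau)=\int_\R g(u(\tau\pm x,x))\,dx$ belong to $H^{k+1.26}_{\mathrm{loc}}(-R,R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
There are $\theta>0$, times $T_j\to\infty$ and solutions $u_j\in\cS$ with marked families $(z_n)_{n\in\cN_j}$ such that
\[
\cN_j\subset[0,T_j],\qquad\#\cN_j\ge\theta T_j,\qquad u_j(z_n)\ge c+\eta .
\]
For $u\in\cS$ and $\lambda\ge\lambda_0$, with $\lambda_0$ a large constant, set
\[
Y_\lambda(u)=\lambda^{2k+2.61}\|\jb{z}^{-2}m^2P_\lambda u\|_{L^2(\R^2)}^2+\|S_N\|_{L^1(\mathcal V_\lambda)}+1_{\{0\text{ is $\lambda$-radiating for }u\}} .
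\]
We claim that, whenever the time $T=T(\lambda)$ of \eqref{eq:scales} is at most $T_j$,
\begin{equation}\label{eq:avg}
\sum_{n\in\cN_j}Y_\lambda(u_j^{z_n})\lesssim\lambda^{-0.01}T_j .
\end{equation}
For the first term, use $\sum_n\jb{z-z_n}^{-4}\lesssim\jb{\operatorname{dist}(t,[0,T_j])}^{-3}$ and $a_\lambda(T_j)^2\lesssim\lambda^{-2s}T_j$. For the second, note that by Lemma~\ref{lem:basic}(ii) each point lies in $O(D)$ of the sets $z_n+\mathcal V_\lambda$. So \eqref{eq:source} bounds the sum by $CD\lambda^{-2s}T_j=C\lambda^{-0.04}T_j$. The third term is controlled by Proposition~\ref{prop:rare}.

The bound \eqref{eq:avg} also holds after the reflection $\check u(t,x)=u(t,-x)$. Summing over dyadic $\lambda$, we find for each $j$ a translate $w_j=u_j^{z_n}$ with
\[
\sum_{\lambda\ge\lambda_0,\ T(\lambda)\le T_j}\big(Y_\lambda(w_j)+Y_\lambda(\check w_j)\big)\lesssim\theta^{-1}.
\]
Let $u\in\cS$ be a locally uniform limit of a subsequence of the $w_j$. Then $u(0)\ge c+\eta$.

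Each $Y_\lambda$ is lower semicontinuous under this convergence. Indeed $m$, $P_\lambda u$ and
\[
S_N=K'*F(u)-K*\big(\partial_tP_{\le N}u\cdot P_{\le N}f(u)\big)
\]
converge pointwise and boundedly, and being $\lambda$-radiating is an open condition. Therefore
\[
\sum_{\lambda\ge\lambda_0}\big(Y_\lambda(u)+Y_\lambda(\check u)\big)<\infty .
\]
Since $m\ge c/2$ on $\Omega$, the $L^2$ norm of $P_\lambda u$ on a compact subset of $\Omega$ is $O(\lambda^{-k-1.305})$. For $\zeta\in C_c^\infty(\Omega)$, the difference $P_\lambda(\zeta u)-P_\lambda(\zeta\tilde P_\lambda u)$ decays in $L^2$ faster than any power of $\lambda$. This proves (i).

For large $\lambda$ the origin is not $\lambda$-radiating, and by Lemma~\ref{lem:clear} it is $\lambda$-clear. Hence $\|P_\lambda G^0_\lambda\|_{L^2(-R,R)}\le\lambda^{-k-1.27}$. By Lemma~\ref{lem:basic}(ii) we have $0\le G^0_\lambda\le G_+\lesssim1$, and $G^0_\lambda=G_+$ on $[-R-1,R+1]$ for large $\lambda$. It follows that $\|P_\lambda G_+\|_{L^2(-R,R)}\lesssim\lambda^{-k-1.27}$. Localising as before gives (ii) for $G_+$. The same argument applied to $\check u$ gives it for $G_-$.
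\end{proof}

\section{Level curves and light rays}\label{sec:tangency}

We show that the solution in Proposition~\ref{prop:limit} cannot exist if $R$ is large. Throughout this section $u\in\cS$ satisfies $u(0)\ge c+\eta$ and property (i) of that proposition.

We first record the regularity of $u$. Locally in $\Omega$, the Sobolev embedding gives
\begin{equation}\label{eq:L5}
\partial_t^ju\in L^2_xL^5_t\qquad\text{for }j\le k+1 .
\end{equation}
By Lemma~\ref{lem:GN} we have $f(u)\in L^2_xH^k_t$. The equation $u_{xx}=u_{tt}+qu+f(u)$ then gives $u\in H^2_xH^{k-1}_t$. Thus $\partial_t^ju$ and $\partial_t^ju_x$ are continuous for $j\le k-2$. Using the equation repeatedly to trade $\partial_x^2$ for $\partial_t^2$, we conclude that
\begin{equation}\label{eq:C5}
u\in C^{k-2}(\Omega)\subset C^5(\Omega).
\end{equation}
We write $\partial_\pm=\partial_t\pm\partial_x$.

\begin{lemma}\label{lem:tangent}
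There is $R=R(A_0,E,c,\eta)\ge1$ such that, for one of the two signs, the diamond $\Delta=\{|t|+|x|<R\}$ contains a point at which
\begin{equation}\label{eq:tangent}
u\in c\,\cC,\qquad\partial_\pm u=0,\qquad u_t\ne0,\qquad\partial_\pm^2u\ne0 .
\end{equation}
\end{lemma}

\begin{proof}
In $\Omega$ we have $\partial_+\partial_-u=-qu-f(u)<0$. So the sets $\Gamma_\pm=\Omega\cap\{\partial_\pm u=0\}$ are $C^4$ curves. Call a number \emph{regular} if it is a regular value of both $u|_{\Gamma_+}$ and $u|_{\Gamma_-}$. By Lemma~\ref{lem:sard} and the bound $\mu(I)\lesssim|I|^{1/3}$, the number $c\gamma$ is regular for $\mu$-almost every $\gamma$.

Consider a point of $\Gamma_\pm$ at which the value of $u$ is regular. There $\nabla u\ne0$, so $u_t\ne0$. Also $\Gamma_\pm$ is not tangent to the direction $\partial_\pm$, since the derivative of $u$ in that direction vanishes. This means that $\partial_\pm^2u\ne0$. It is thus enough to find a point of $\Delta\cap(\Gamma_+\cup\Gamma_-)$ at which $u$ takes a regular value in $c\,\cC$.

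Fix $n\ge0$ with $c8^{-n}<\eta$. The first interval of generation $n$ in the construction of $c\,\cC$ has two children. Choose a regular value in $c\,\cC$ from each of them. These values satisfy
\[
c\le c_1,\qquad c_1+6c\,8^{-n-1}\le c_2<c+\eta .
\]
Assume that neither level set $\{u=c_i\}$ meets $\Gamma_+\cup\Gamma_-$ in $\Delta$. Then each component of $\Delta\cap\{u=c_i\}$ is either a spacelike graph $t=t(x)$ with $|t'|<1$, or a timelike graph $x=x(t)$ with $|x'|<1$. In both cases it runs to $\partial\Delta$ at both ends.

Along a spacelike component, the function \eqref{eq:stream} satisfies $\frac{d}{dx}\Theta\ge e-|p|\ge c^2/(2A_0)$. So the extent of this component in $x$ is at most $R_0=2A_0E/c^2$. Let $R\ge16R_0$. Then only timelike components meet $\frac12\Delta$.

Since $u(0)>c_2$, the energy bound gives a point $(0,x)$ with $|x|\le R_0$ at which $u=c_2$. The timelike curve through this point stays in $\frac15\Delta$ for $|t|\le R/16$. By uniform continuity, $u>c_1$ within a fixed distance of this curve. Consequently
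\begin{equation}\label{eq:area}
\big|\tfrac14\Delta\cap\{u>c_1\}\big|\gtrsim R .
\end{equation}
Let $\zeta\ge0$ equal $1$ on $\frac14\Delta$, be supported in $\frac12\Delta$, and satisfy $|\nabla\zeta|\lesssim1/R$. We apply the divergence theorem to the vector field $\zeta\,(u_t,-u_x)$ on $\{u>c_1\}$. Its outward normal component is $\zeta(u_x^2-u_t^2)/|\nabla u|$, which is nonnegative because the boundary is timelike. Hence
\[
\iint_{u>c_1}\zeta\,(qu+f(u))\le\iint_{u>c_1}|\nabla\zeta||\nabla u|\lesssim\frac1R\iint_\Delta|u||\nabla u|\lesssim1 .
\]
This contradicts \eqref{eq:area} for large $R$. All constants in this argument depend only on $A_0,E,c,\eta$.
\end{proof}

The next lemma is where the sign of the singularity matters: a tangency cannot be cancelled by anything else on the same light ray.

\begin{lemma}\label{lem:singular}
If \eqref{eq:tangent} holds at a point of $\Delta$, then $G_\pm\notin H^{k+1.26}_{\mathrm{loc}}(-R,R)$ for the corresponding sign.
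\end{lemma}

\begin{proof}
By reflection we may take the sign $+$. Put $U(\tau,x)=u(\tau+x,x)$, and let $(\tau_0,x_0)$ be the given point. Then $|\tau_0|<R$, and at this point
\[
U\in c\,\cC,\qquad U_x=0,\qquad U_\tau\ne0,\qquad U_{xx}\ne0 .
\]
Suppose that $G_+\in H^{k+1.26}_{\mathrm{loc}}(-R,R)$. By the Sobolev embedding, $\partial_\tau^{k+1}G_+\in L^{25/6}_{\mathrm{loc}}(-R,R)$.

Let $g_\delta$ be the mollification of $g$ by a nonnegative kernel supported in $[-\delta,\delta]$, where $\delta<c/4$. Then $\mu_\delta=g_\delta^{(k+1)}$ is nonnegative, and the $g_\delta$ are locally bounded in $C^k$. For $|\tau|\le R$, the functions $g_\delta(U)$ are supported in a fixed compact subset of $\Omega$, by Lemma~\ref{lem:basic}(ii). The chain rule gives
\[
\partial_\tau^{k+1}\int g_\delta(U)\,dx=J_\delta+Z_\delta,\qquad J_\delta(\tau)=\int\mu_\delta(U)\,U_\tau^{k+1}\,dx .
\]
Since $k+1$ is even, the integrand of $J_\delta$ is nonnegative. The remainder $Z_\delta$ is a sum of terms
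\[
\int g_\delta^{(i)}(U)\,\partial_\tau^{j_1}U\cdots\partial_\tau^{j_i}U\,dx,\qquad i\le k,\quad j_1+\dots+j_i=k+1 .
\]
At most one of the orders $j_1,\dots,j_i$ exceeds $k-2$. By \eqref{eq:L5} and \eqref{eq:C5}, $Z_\delta$ is bounded in $L^5(-R,R)$ uniformly in $\delta$. For smooth $\varphi$ supported in a fixed small neighbourhood of $\tau_0$, it follows that
\begin{equation}\label{eq:upper}
\limsup_{\delta\to0}\int\varphi J_\delta\,d\tau\lesssim\|\varphi\|_{L^{25/19}} .
\end{equation}
Here and in the rest of this proof, constants may depend on $u$.

By the implicit function theorem there is a $C^4$ curve $x(\tau)$ through $(\tau_0,x_0)$ on which $U_x=0$. Put $\beta_y(\tau)=U(\tau,x(\tau)+y)$. On a small closed interval $I$ centred at $\tau_0$, and for small $y$, we have
\[
|\beta_y'|\approx1,\qquad|U_\tau(\tau,x(\tau)+y)|\approx1,\qquad|\beta_y-\beta_0|\le Cy^2 .
\]
For small $\rho>0$, choose $0\le\varphi\le1$ which equals $1$ on
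\[
\{\tau\in I:\ \operatorname{dist}(\beta_0(\tau),c\,\cC)\le(C+1)\rho\}
\]
and whose support has measure $O(\rho^{2/3})$. Let $|y|\le\rho^{1/2}$ and $\delta\le\rho$. Then $\varphi=1$ at every point of $I$ where $\mu_\delta(\beta_y)\ne0$. Moreover $\beta_y(I)$ contains a fixed neighbourhood of the point $\beta_0(\tau_0)\in c\,\cC$. By positivity we may discard the rest of the integral defining $J_\delta$, and we get
\[
\int\varphi J_\delta\,d\tau\gtrsim\int_{|y|\le\rho^{1/2}}\int_I\mu_\delta(\beta_y(\tau))\,d\tau\,dy\gtrsim\rho^{1/2}.
\]
Comparison with \eqref{eq:upper} gives $\rho^{1/2}\lesssim\rho^{38/75}$. This is false for small $\rho$, because $38/75>1/2$.
\end{proof}

\begin{theorem}[Decay below one singular level]\label{thm:level}
Let $f$ be a defocusing nonlinearity of the form \eqref{eq:f}, with $k\ge7$ odd and $c,\varepsilon>0$. Then for every class $\cQ$ and all $E,\eta>0$, the density \eqref{eq:density} satisfies $\theta_\eta(T)\to0$ as $T\to\infty$.
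\end{theorem}

\begin{proof}
Otherwise, apply Proposition~\ref{prop:limit} with the constant $R$ from Lemma~\ref{lem:tangent}. By Lemmas~\ref{lem:tangent} and~\ref{lem:singular}, the resulting solution cannot have both of the properties (i) and (ii).
\end{proof}

\section{Spreading of all solutions}\label{sec:final}

It remains to move the singular level to zero. For a defocusing $f\in C^1$ put
\[
d_T(f,B)=\sup\frac1T\int_0^T\|u(t)\|_{L^\infty}\,dt,
\]
where the supremum is over all $q\in\cQ$ and all solutions of \eqref{eq:main} whose data have norm at most $B$ in $H^1\times L^2$. We say that $f$ is \emph{spreading} for $\cQ$ if $d_T(f,B)\to0$ as $T\to\infty$, for every $B$.

Theorem~\ref{thm:level} bounds $u$ from above only. The following observation shows that this is enough.

\begin{lemma}\label{lem:negative}
Let $f$ be defocusing, and let $u$ be a solution of energy at most $E$ along which $|f(u)|\le\Lambda|u|$. Suppose that $0<c\le1$ and that $u\le2c$ whenever $|t-t_0|\le c^{-2/5}$. Then $\|u(t_0)\|_{L^\infty}\le C(A_0,E,\Lambda)\,c^{1/25}$.
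\end{lemma}

\begin{proof}
Suppose that $u(t_0,x_0)=-a<0$, and put $\rho=c^{-2/5}$. Let $\zeta$ be a bump function at scale $\rho$, supported in the disc of radius $\rho$ around $(t_0,x_0)$ and equal to $1$ on the disc of half that radius. Testing the equation with $\zeta$ gives $\iint\zeta\,(qu+f(u))=O(\rho^{-1/2})$. The set where $u>0$ contributes $O(c\rho^2)$ to this integral. On the other hand, $u\le-a/2$ on a disc of radius $\approx a^2$. Hence $a^5\lesssim\rho^{-1/2}+c\rho^2=2c^{1/5}$.
\end{proof}

For $r\in\{1,2,3,4,\infty\}$ let
\[
\fF_r=\{f\in C^r(\R):\ uf(u)\ge0,\ \ f^{(j)}(0)=0\text{ for }j\le\min(r,4)\}.
\]
With the topology of $C^r_{\mathrm{loc}}$, this space is completely metrisable.

\begin{theorem}[Generic nonlinearities spread every solution]\label{thm:main}
\leavevmode
\begin{enumerate}[i.]
\item For every class $\cQ$ and every $r\in\{1,2,3,4,\infty\}$, the nonlinearities that are spreading for $\cQ$ form a dense $G_\delta$ subset of $\fF_r$.
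\item Let $f_*\in\fF_\infty$, let $k\ge7$ be odd, and let $\varepsilon,\delta>0$. Then the $C^k$ nonlinearity
\begin{equation}\label{eq:explicit}
f(u)=f_*(u)+\varepsilon\chi(u/\delta)\sum_{j\ge1}g_{k+2j,\,2^{-j}\delta}(u)
\end{equation}
is spreading for every class $\cQ$.
\end{enumerate}
\end{theorem}

For $f_*(u)=(1-\chi(u/\delta))u^3$, the function \eqref{eq:explicit} equals $u^3$ when $|u|\ge2\delta$.

\begin{proof}
(i) For $n\ge1$ let
\[
\mathcal O_n=\{f\in\fF_r:\ d_T(f,n)<1/n\text{ for some }T\ge1\}.
\]
By conservation of energy, solutions that start in the ball of radius $B$ stay in a ball of some radius $B'$. Cutting time into intervals of length $T_0$, we get
\[
\limsup_{T\to\infty}d_T(f,B)\le d_{T_0}(f,B')\qquad\text{for every }T_0 .
\]
Hence $\bigcap_n\mathcal O_n$ is exactly the set of spreading nonlinearities in $\fF_r$. For fixed $T$ and $B$, the energy inequality and Gronwall's lemma show that $f\mapsto d_T(f,B)$ is continuous on $\fF_1$. So $\mathcal O_n$ is open, and by Baire's theorem it remains to prove that it is dense.

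The space $\fF_\infty$ is dense in $\fF_r$ for $r\le4$. Indeed $(1-\chi(\cdot/\rho))f\to f$ in $C^r$ as $\rho\to0$, and mollifying with a nonnegative kernel at a scale much smaller than $\rho$ preserves the sign condition.

So let $f_0\in\fF_\infty$, and let $k\ge7$ be odd and as large as we like. For $c,\varepsilon\le1$, Theorem~\ref{thm:level} with $\eta=c$ and Lemma~\ref{lem:negative} give
\[
\limsup_{T\to\infty}d_T(f_0+\varepsilon g_{k,c},n)\le Cc^{1/25}.
\]
The constant does not depend on $c$ or $\varepsilon$, because $0\le g_{k,c}(u)\le u_+^k/k!$. Choose $c$ so that $Cc^{1/25}<1/n$. For small $\varepsilon$, the function $f_0+\varepsilon g_{k,c}$ is as close to $f_0$ in $C^k_{\mathrm{loc}}$ as we wish, and it satisfies $d_T<1/n$ for some $T$. By continuity, this inequality persists when $g_{k,c}$ is replaced by a sufficiently fine nonnegative mollification. We obtain an element of $\fF_\infty\cap\mathcal O_n$ close to $f_0$.

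(ii) Put $c_j=2^{-j}\delta$, and let $f_j$ be given by \eqref{eq:explicit} with the sum starting at the index $j$. Thus $f_1=f$. Because of the factorials in \eqref{eq:g}, the series for $f_j$ converges in $C^{k+2j}_{\mathrm{loc}}$. The function $(1-\chi(\cdot/\delta))g_{k+2j,c_j}$ is smooth, since $2c_j\le\delta$. Therefore $f_j$ has the form \eqref{eq:f}, with $k+2j$ and $c_j$ in place of $k$ and $c$.

We claim that, for every $j$, the conclusion of Theorem~\ref{thm:level} holds for the nonlinearity $f$ at the level $c_j$. For $j=1$ this is the theorem itself. Assume it at the level $c_{j-1}$, and let $E,\eta,\theta>0$. By Theorem~\ref{thm:level} for $f_j$, there is an integer $T_0$ with the following property. A solution with nonlinearity $f_j$ and energy at most $E$ reaches $c_j+\eta/2$ in at most $\theta T_0$ out of any $T_0$ consecutive unit time intervals.

Let $u$ be a solution with nonlinearity $f$ and energy at most $E$. Call a block $[nT_0,(n+1)T_0]$ \emph{good} if $u\le c_{j-1}+\eta'$ throughout it. On a good block we have $|f(u)-f_j(u)|\lesssim\eta'|u|$. Compare $u$ with the solution for $f_j$ that has the same data at time $nT_0$; its energy is also at most $E$. If $\eta'$ is small, Gronwall's lemma shows that the two differ by at most $\eta/2$ on the block. By the induction hypothesis, the proportion of blocks in $[0,T]$ that are not good tends to zero, uniformly in $u$. So the density of unit intervals in which $u$ reaches $c_j+\eta$ is at most $\theta+o(1)$. This proves the claim.

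Lemma~\ref{lem:negative} now gives $\limsup_Td_T(f,B)\lesssim c_j^{1/25}$ for all large $j$. Hence $f$ is spreading.
\end{proof}

\begin{corollary}[Destruction of Anderson localisation]\label{cor:local}
If $f$ is spreading for $\cQ$, then \eqref{eq:spread} holds uniformly for $q\in\cQ$ and for bounded data. In particular, \eqref{eq:linear} fails for every nonzero finite energy solution, and no such solution is periodic, quasi-periodic or almost periodic in time. This applies to every realisation of the Anderson potential \eqref{eq:anderson}, for generic $f\in\fF_r$ and for every $f$ of the form \eqref{eq:explicit}.
\end{corollary}

\begin{proof}
We have the momentum identity
\[
\partial_t(u_tu_x)=\partial_x\big(e-qu^2-2F(u)\big)+\tfrac12q'u^2 .
\]
For $\rho\ge1$, test it with the compactly supported function $\varphi(x)$ whose derivative is $1_{[y,y+1]}-\rho^{-1}1_{[y,y+\rho]}$. Since $|\varphi|\le1$ and $F(u)\lesssim u^2$, we obtain
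\[
\frac1T\int_0^T\!\!\int_y^{y+1}e\,dx\,dt\lesssim\frac1T+\frac1\rho+\frac\rho T\int_0^T\|u(t)\|_{L^\infty}^2\,dt .
\]
Letting first $T\to\infty$ and then $\rho\to\infty$ gives \eqref{eq:spread}. If a solution also satisfies \eqref{eq:linear}, then its conserved energy is zero. Finally, every solution with a precompact orbit satisfies \eqref{eq:linear}.
\end{proof}

\begin{remark}\label{rem:limits}
The argument rests on the medium being smoother than the nonlinearity. For a fixed $k$ it uses only finitely many derivatives of $q$, in \eqref{eq:wkb}, but many more than $k$. It therefore says nothing about white noise potentials, analytic nonlinearities or lattice models. The condition $f=O(u^5)$ produces the weight $m^4$, which matches the Strichartz estimate in Lemma~\ref{lem:waves}(ii). With a cubic term, the interaction of high-frequency waves travelling together would not be perturbative on the time scale \eqref{eq:scales}. This is why our spreading nonlinearities approximate $u^3$ in $C^2$ but not in $C^3$.
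\end{remark}

\appendix
\section{Appendix: Three classical results}

\begin{lemma}[Gagliardo--Nirenberg inequality \cite{Nir}, in product form]\label{lem:GN}
Let $I$ be an interval and let $j_1+\dots+j_i=j$. Then
\[
\|v^{(j_1)}\cdots v^{(j_i)}\|_{L^2(I)}\le C(i,j,|I|)\,\|v\|_{L^\infty(I)}^{i-1}\|v\|_{H^j(I)} .
\]
\end{lemma}

\begin{lemma}[Christ--Kiselev \cite{CK}; for the vector-valued form see \cite{SS}]\label{lem:CK}
Let $X,Y$ be Banach spaces, let $1\le\nu<\nu_1<\infty$, and let $\mathcal K(x,y):X\to Y$ be a strongly measurable, locally bounded kernel. Suppose that $G\mapsto\int\mathcal K(x,y)G(y)\,dy$ is bounded from $L^\nu(\R;X)$ to $L^{\nu_1}(\R;Y)$. Then so is $G\mapsto\int_{y<x}\mathcal K(x,y)G(y)\,dy$, and its norm is larger by at most a factor $C(\nu,\nu_1)$.
\end{lemma}

\begin{lemma}[Sard's theorem, {\cite[Theorem 3.4.3]{Fed}}]\label{lem:sard}
For $n\ge1$, the set of critical values of a real $C^n$ function on an open subset of $\R$ has zero Hausdorff measure of dimension $1/n$.
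\end{lemma}

\end{document}
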